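\documentclass[10pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Lip}{\mathcal{L}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Diff}{{\rm Diff}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\id}{{\rm Id}}
\newcommand{\eps}{\varepsilon}

\title{The smooth actions of a random group of positive density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C85 (primary), 20P05, 37C50, 37B10}
\keywords{random group, Zimmer program, complexity, shadowing, subshift}

\begin{document}

\begin{abstract}
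Gromov conjectured that a random group does not act smoothly on any compact manifold. Fisher and Silberman proved this for volume preserving actions, in a model with infinitely many relators. We show that no invariant volume is needed: if random relators are imposed with positive density at infinitely many lengths, then almost surely every $C^{1+\beta}$ action of the resulting group on a compact manifold, of any dimension, has image of order at most two. If one of the lengths is odd, every such action is trivial.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the actions of groups whose relators are chosen at random. Fix $m\geq2$, let $F$ be the free group on $a_1,\dots,a_m$, and set $S:=\{a_1^{\pm1},\dots,a_m^{\pm1}\}$. Let $W_\ell$ denote either the set of all words of length $\ell$ over $S$ (the {\em plain model}) or the set of reduced words of length $\ell$ (the {\em reduced model}). Fix $\kappa>0$ and positive integers $\ell_1<\ell_2<\cdots$, and let $R_i$ consist of $\lceil e^{\kappa\ell_i}\rceil$ words drawn independently and uniformly from $W_{\ell_i}$. We call
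$$
G:=\langle a_1,\dots,a_m\mid R_1\cup R_2\cup\cdots\rangle
$$
a {\em random group of positive density}. This is the iterated form of Gromov's density model~\cite{Gromov,Ollivier3}. Write $F^+$ for the subgroup of $F$ formed by the elements of even length and $G^+$ for its image in $G$. The index of $G^+$ is two if every $\ell_i$ is even, and otherwise $G^+=G$.

Most of what is known about groups that fail to act on manifolds comes from the Zimmer program (see~\cite{Fisher}). Brown, Fisher and Hurtado~\cite{BFH}, and later An, Brown and Zhang~\cite{ABZ}, proved finiteness theorems for actions of higher rank lattices on manifolds of small dimension; see also~\cite{TZ} for recent work on groups with property (T). Gromov conjectured something stronger for random groups: in a suitable model, they should have no nontrivial smooth action on a compact manifold of any dimension (see~\cite{Fisher,FS}).

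The closest earlier result is due to Fisher and Silberman~\cite{FS}, who proved the conjecture for {\em volume preserving} actions of iterated random quotients. They use the volume twice, first to find a measurable invariant metric and then to apply a theorem of Zimmer on discrete spectrum. They left the general case open as~\cite[Conjecture 4.3]{FS}, which asserts that in an appropriate model every action of a random group preserves a smooth volume, and a version of which they attribute to Higson. Without an invariant measure, the results known to us are one dimensional or linear. Navas~\cite{Navas} showed that $C^{3/2+\eps}$ actions of Kazhdan groups on the circle are finite, Orlef~\cite{Orlef} showed that random groups are not left-orderable, and Kozma and Lubotzky~\cite{KL} ruled out linear representations of any fixed degree. We prove:

\begin{theorem}\label{thm:main}
Let $G$ be a random group of positive density. Almost surely, for every compact smooth manifold $M$ and every $0<\beta\leq1$, every homomorphism $G\to\Diff^{1+\beta}(M)$ is trivial on $G^+$. In particular, if some $\ell_i$ is odd, then almost surely $G$ has no nontrivial $C^{1+\beta}$ action on any compact manifold.
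\end{theorem}

The manifold may be disconnected and may have boundary. The groups to which the theorem applies need not collapse. Ollivier showed that in the plain model, if $\kappa<\log(m/\sqrt{2m-1})$ and the $\ell_i$ grow fast enough, then with probability arbitrarily close to $1$ each group $\langle a_1,\dots,a_m\mid R_1\cup\dots\cup R_i\rangle$ is infinite, hyperbolic and of geometric dimension two (see~\cite{Ollivier1,Ollivier2} and~\cite[Chapter II]{Ollivier3}). In this case $G$ is infinite and torsion free. Thus Theorem~\ref{thm:main} proves Gromov's conjecture, and with it the conjecture of Fisher and Silberman, in the iterated density model. As in~\cite{FS}, the model has infinitely many relators. We make no claim about finitely presented random groups, or about actions that are only $C^1$ or $C^0$.

The same method handles actions on shifts. Recall that a {\em subshift} is a closed, shift invariant set $X\subseteq\A^\Z$, where $\A$ is finite, and that $\Aut(X)$ is the group of homeomorphisms of $X$ commuting with the shift. Obstructions to embedding a group in $\Aut(X)$ were found in~\cite{CFKP} when $X$ has zero entropy. For random groups the entropy plays no role:

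\begin{theorem}\label{thm:shift}
Let $G$ be a random group of positive density. Almost surely, for every subshift $X$, every homomorphism $G\to\Aut(X)$ is trivial on $G^+$.
\end{theorem}

Our strategy resembles that of Cyr and Kra~\cite{CK}. They turn an automorphism of a shift into a coloring of $\Z^2$ and observe that a large block of this coloring is determined by a small amount of initial data, so that few blocks occur. A theorem of Quas and Zamboni then makes the coloring periodic, and the period is read back as a relation in the group. We color the words of the free group instead, and the random relators take the place of the theorem of Quas and Zamboni: in a small family of colorings, any member that vanishes on the relators vanishes on almost all words. For shifts, the count of Cyr and Kra shows directly that the family is small. For diffeomorphisms the direct count is far too large, because errors grow exponentially along a word. The main step is a shadowing lemma showing that, along a typical word of length $\ell$, it suffices to know the generators to within $e^{-\eps\ell}$, for any $\eps>0$. Weighing the number of random relators against the size of a space of representations is also the principle behind~\cite{KL}, where that space is an algebraic variety.

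\section{Complexity}\label{sec:complexity}

\subsection{Colorings of words}
Throughout, one of the two models is fixed. Groups act on the left, so the rightmost letter of a word acts first, and we regard an action of $G$ as an action of $F$ in which the relators act trivially.

A {\em coloring} of $W_\ell$ is a map $\eta\colon W_\ell\to\{0,1\}$, and $|\eta|$ denotes the proportion of words $w\in W_\ell$ with $\eta(w)=1$.

\begin{definition}
A {\em family of colorings} is a sequence $\Y=(\Y_\ell)_{\ell\in\N}$, where $\Y_\ell$ is a nonempty set of colorings of $W_\ell$. Its {\em complexity} is $P_\Y(\ell):=|\Y_\ell|$. We say that $\Y$ is {\em $\kappa$-small} if
$$
\lim_{\ell\to\infty}e^{-\kappa\ell}\log P_\Y(\ell)=0.
$$
\end{definition}

To pass from colorings back to the group, we vary the two leftmost letters of a word. For $b\in S$, set
$$
V_b:=\{ta\colon a,t\in S,\ a\neq b^{-1},\ t\neq a^{-1}\}.
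$$
If $\ell\geq3$ and $u\in W_{\ell-2}$ has leftmost letter $b$, write $V(u):=V_b$. In both models, $vu\in W_\ell$ for all $v\in V(u)$. We say that $u$ is {\em blank} for a coloring $\eta$ of $W_\ell$ if $\eta(vu)=0$ for all $v\in V(u)$. Every $u$ that is not blank is the suffix of a word of color $1$, and $|W_\ell|\leq4m^2|W_{\ell-2}|$. Therefore
\begin{equation}\label{eq:blank}
\frac{|\{u\in W_{\ell-2}\colon u\text{ is blank for }\eta\}|}{|W_{\ell-2}|}\geq1-4m^2|\eta|.
\end{equation}

\begin{lemma}\label{lem:letters}
Suppose $F$ acts on a set containing the points $z$ and $x$, and let $b\in S$. If $vz=x$ for all $v\in V_b$, then $x=z$ and this point is fixed by $F^+$.
\end{lemma}
\begin{proof}
Let $a,a'\in S\setminus\{b^{-1}\}$. Since $|S|\geq4$, there is a letter $t\notin\{a^{-1},(a')^{-1}\}$. Then $taz=x=ta'z$, and so $az=a'z$. Call this common point $z'$.

Given any $t\in S$, choose $a\notin\{b^{-1},t^{-1}\}$. Then $tz'=taz=x$. Applying this with $t=a^{-1}$, for some $a\neq b^{-1}$, gives $x=a^{-1}z'=z$. Hence $tz'=z$ for every $t\in S$, and since $S$ is symmetric, also $tz=z'$ for every $t\in S$. Thus every word of even length fixes $z$.
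\end{proof}

\subsection{Colorings from automorphisms of a shift}
A {\em block code of range $N$} is a map $\varphi\colon\A^\Z\to\A^\Z$ that commutes with the shift and for which $(\varphi x)(0)$ depends only on $x(-N),\dots,x(N)$. By the Curtis-Hedlund-Lyndon Theorem~\cite{Hedlund}, every automorphism of a subshift $X\subseteq\A^\Z$ is the restriction of a block code.

Fix $\A$ and $N,k\in\N$. Given a tuple $\varphi=(\varphi_s)_{s\in S}$ of block codes of range $N$ and a word $w=s_\ell\cdots s_1$, write $\varphi_w:=\varphi_{s_\ell}\circ\dots\circ\varphi_{s_1}$. For $x\in\A^\Z$, define
$$
\eta_{\varphi,x}(w):=\begin{cases}0&\text{if }(\varphi_wx)(j)=x(j)\text{ for all }|j|\leq k,\\1&\text{otherwise.}\end{cases}
$$
Let $\Y(\A,N,k)$ be the family of all colorings obtained in this way. The following is the count of~\cite[Lemma 2.1]{CK}, with words in several block codes replacing the powers of a single one.

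\begin{lemma}\label{lem:shift-count}
The family $\Y=\Y(\A,N,k)$ satisfies $\log P_\Y(\ell)=O(\ell)$. In particular, it is $\kappa$-small for every $\kappa>0$.
\end{lemma}
\begin{proof}
If $w\in W_\ell$, then $\varphi_w$ has range $N\ell$. So the coloring $\eta_{\varphi,x}$ of $W_\ell$ is determined by $\varphi$ and by the symbols $x(j)$ with $|j|\leq N\ell+k$. The number of tuples $\varphi$ is finite and independent of $\ell$, and there are $|\A|^{2N\ell+2k+1}$ choices for these symbols.
\end{proof}

\subsection{Colorings from actions on a manifold}
Let $M$ be a closed Riemannian manifold of dimension $d\geq1$, not necessarily connected, and let $\dist$ be the minimum of $1$ and the Riemannian distance. For actions $\alpha,\alpha'$ of $F$ on $M$ by homeomorphisms, set
$$
\Delta(\alpha,\alpha'):=\max_{s\in S}\max_{x\in M}\dist(\alpha(s)x,\alpha'(s)x).
$$
For $L\in\N$, let $\Lip(M,L)$ be the set of actions $\alpha$ such that $\alpha(s)$ is $L$-Lipschitz for all $s\in S$. Every $C^1$ action lies in some $\Lip(M,L)$. At a given resolution, a Lipschitz map is described by a finite table, just as a block code is. This gives a crude form of an estimate of Kolmogorov and Tikhomirov~\cite{KT}:

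\begin{lemma}\label{lem:cells}
There is a constant $C=C(M,L,m)$ such that for all $0<\rho\leq1$, the set $\Lip(M,L)$ can be partitioned into at most $\exp(C\rho^{-d-1})$ sets of $\Delta$-diameter at most $\rho$.
\end{lemma}
\begin{proof}
Let $\tau:=\rho/(2L+2)$. Choose a finite set $Z\subset M$ with $|Z|=O(\rho^{-d})$ and a map $q\colon M\to Z$ with $\dist(x,q(x))\leq\tau$ for all $x$. Partition $\Lip(M,L)$ according to the table $\bigl(q(\alpha(s)z)\bigr)_{s\in S,z\in Z}$. If $\alpha$ and $\alpha'$ have the same table, then comparing $x$ with $q(x)$ gives
$$
\dist(\alpha(s)x,\alpha'(s)x)\leq L\tau+2\tau+L\tau=\rho.
$$
The logarithm of the number of tables is at most $2m|Z|\log|Z|=O(\rho^{-d-1})$.
\end{proof}

Let $\eps>0$. For each $\ell$, fix such a partition with $\rho=e^{-\eps\ell}$ and call its elements {\em $\ell$-cells}. An $\ell$-cell $\mathcal C$ defines a coloring of $W_\ell$ by
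$$
\eta_{\mathcal C}(w):=\begin{cases}0&\text{if }\alpha'(w)=\id\text{ for some }\alpha'\in\mathcal C,\\1&\text{otherwise.}\end{cases}
$$
By Lemma~\ref{lem:cells}, the resulting family $\Y=\Y(M,L,\eps)$ satisfies
\begin{equation}\label{eq:comp}
\log P_\Y(\ell)\leq Ce^{(d+1)\eps\ell},
\end{equation}
and so it is $\kappa$-small when $\eps<\kappa/(d+1)$.

\subsection{Orbits determined by a cell}
The Lipschitz bound only lets us follow a given point along a word of length $\ell$ if the generators are known to within about $L^{-\ell}$, and the cells allowed by~\eqref{eq:comp} may be much coarser. We get around this by allowing the initial point to move.

\begin{definition}\label{def:stable}
Let $\alpha$ be an action of $F$ on $M$ and let $\eps>0$. A word $u\in W_n$ is {\em $(\alpha,\eps)$-stable} if there exists $x\in M$ with the following property: for every action $\alpha'$ by homeomorphisms with $\Delta(\alpha,\alpha')\leq e^{-\eps n}$, there exists $y\in M$ such that
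$$
\dist(y,x)\leq e^{-\eps n/2}\quad\text{and}\quad\dist(\alpha'(u)y,\alpha(u)x)\leq e^{-\eps n/2}.
$$
\end{definition}

We find stable words using the invertible case of the multiplicative ergodic theorem.

\begin{theorem}[Oseledets~\cite{Oseledets}; see also~\cite{KM}]\label{thm:oseledets}
Let $\Phi$ be an invertible measure preserving transformation of a standard probability space. Let $(D_n)$ be a linear cocycle over $\Phi$ on a measurable bundle $E$ of $d$-dimensional Euclidean spaces, with $\|D_1\|$ and $\|D_1^{-1}\|$ bounded. Then for almost every point $p$ there are a splitting $E_p=E^1\oplus\dots\oplus E^h$ and real numbers $\lambda_1,\dots,\lambda_h$ such that for each $i$, as $n\to\infty$:
\begin{enumerate}
\item $\frac1n\log|D_n(p)\xi|\to\lambda_i$, uniformly over unit vectors $\xi\in E^i$;
\item if $h>1$, then $\frac1n\log\sin\angle\bigl(D_n(p)E^i,\bigoplus_{i'\neq i}D_n(p)E^{i'}\bigr)\to0$.
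\end{enumerate}
\end{theorem}

The next lemma is a finite time relative of Katok's shadowing for nonuniformly hyperbolic systems~\cite{Katok}, and is proved by the classical Lyapunov-Perron method. Since the perturbation is exponentially small in the length of the orbit, zero exponents cause no difficulty.

\begin{lemma}\label{lem:stable}
Let $\alpha\colon F\to\Diff^{1+\beta}(M)$ be an action, where $0<\beta\leq1$, and let $\eps>0$. Then the proportion of $(\alpha,\eps)$-stable words in $W_n$ tends to $1$ as $n\to\infty$.
\end{lemma}
\begin{proof}
Let $\Omega\subseteq S^\Z$ be the set of sequences $\omega$ such that $\omega_{j+n}\cdots\omega_{j+1}\in W_n$ for all $j\in\Z$ and $n\in\N$, and let $(\sigma\omega)_j:=\omega_{j+1}$. Write $w_n(\omega):=\omega_n\cdots\omega_1$. Let $\nu$ be the $\sigma$-invariant probability measure on $\Omega$ for which each $w_n(\omega)$ is uniformly distributed in $W_n$. (It is a Bernoulli measure in the plain model and a Markov measure in the reduced model.) The map
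$$
\Phi(\omega,x):=(\sigma\omega,\alpha(\omega_1)x)
$$
is a homeomorphism of the compact space $\Omega\times M$. Take any probability measure on $\Omega\times M$ that projects to $\nu$, and let $\mu$ be a weak* limit point of the Ces\`aro averages of its images under the powers of $\Phi$. Then $\mu$ is $\Phi$-invariant and projects to $\nu$.

Apply Theorem~\ref{thm:oseledets} to $\mu$ and the cocycle $D_n(\omega,x):=D_x\alpha(w_n(\omega))$, and fix $(\omega,x)$ satisfying its conclusion. We claim that $w_n(\omega)$ is $(\alpha,\eps)$-stable for all large $n$. This suffices: the set of $\omega$ for which $w_n(\omega)$ is eventually stable is Borel, the claim shows that it has full $\nu$-measure, and the lemma follows by dominated convergence.

\medskip

\noindent{\em Step 1: the linear equation.} Set $x_j:=\alpha(w_j(\omega))x$, with $x_0=x$, and set $A_j:=D_{x_{j-1}}\alpha(\omega_j)$. Then $D_j=A_j\cdots A_1$ maps $T_xM$ to $T_{x_j}M$, and $D_0=\id$. Let $\pi_i$ be the projection of $T_xM$ onto $E^i$ along the other summands. By Theorem~\ref{thm:oseledets}, each of the quantities
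$$
e^{-\lambda_ij}\bigl\|D_j|_{E^i}\bigr\|,\qquad e^{\lambda_ij}\bigl\|(D_j|_{E^i})^{-1}\bigr\|,\qquad\bigl\|D_j\pi_iD_j^{-1}\bigr\|
$$
is $e^{o(j)}$. (For $h>1$, the last is the reciprocal of the sine in the theorem.) Since
$$
D_j\pi_iD_k^{-1}=(D_j|_{E^i})\,(D_k|_{E^i})^{-1}\,(D_k\pi_iD_k^{-1}),
$$
there are numbers $K_n=e^{o(n)}$ such that
\begin{equation}\label{eq:tempered}
\|D_j\pi_iD_k^{-1}\|\leq K_ne^{\lambda_i(j-k)}\quad\text{for all }i\text{ and all }0\leq j,k\leq n.
\end{equation}
For $\zeta=(\zeta_1,\dots,\zeta_n)$ with $\zeta_k\in T_{x_k}M$, and for $0\leq j\leq n$, define
$$
(Q\zeta)_j:=\sum_{i\colon\lambda_i\leq0}\ \sum_{k=1}^{j}D_j\pi_iD_k^{-1}\zeta_k\ -\sum_{i\colon\lambda_i>0}\ \sum_{k=j+1}^{n}D_j\pi_iD_k^{-1}\zeta_k\ \in T_{x_j}M.
$$
As $A_jD_{j-1}=D_j$, all terms with $k\neq j$ cancel in $(Q\zeta)_j-A_j(Q\zeta)_{j-1}$. As $\sum_i\pi_i=\id$, what remains is
\begin{equation}\label{eq:solve}
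(Q\zeta)_j-A_j(Q\zeta)_{j-1}=\zeta_j\quad\text{for }1\leq j\leq n.
\end{equation}
There are at most $dn$ terms in $(Q\zeta)_j$, and each has $\lambda_i(j-k)\leq0$. So by~\eqref{eq:tempered},
\begin{equation}\label{eq:norm}
\max_j|(Q\zeta)_j|\leq dnK_n\max_k|\zeta_k|.
\end{equation}

\medskip

\noindent{\em Step 2: the nonlinear equation.} Because $M$ is compact and the finitely many maps $\alpha(s)$ are $C^{1+\beta}$, there are $r_0,C_0>0$ with the following property. Suppose $s\in S$ and $z\in M$, and suppose $g\colon M\to M$ is continuous and uniformly within $\rho\leq r_0$ of $\alpha(s)$. Then $\xi\mapsto\exp_{\alpha(s)z}^{-1}(g(\exp_z\xi))$ is defined and continuous on $\{\xi\in T_zM\colon|\xi|\leq r_0\}$, and
\begin{equation}\label{eq:taylor}
\bigl|\exp_{\alpha(s)z}^{-1}(g(\exp_z\xi))-D_z\alpha(s)\xi\bigr|\leq C_0\bigl(\rho+|\xi|^{1+\beta}\bigr).
\end{equation}
Put $r:=e^{-\eps n/2}$. Since $K_n=e^{o(n)}$, for all large $n$ we have
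\begin{equation}\label{eq:large}
r\leq r_0\quad\text{and}\quad2C_0\,dnK_n\,r^\beta\leq1.
\end{equation}
Fix such an $n$, and let $\alpha'$ be any action by homeomorphisms with $\Delta(\alpha,\alpha')\leq e^{-\eps n}=r^2$. Consider the compact convex set
$$
B:=\{\xi=(\xi_0,\dots,\xi_n)\colon\xi_j\in T_{x_j}M\text{ and }|\xi_j|\leq r\text{ for all }j\}.
$$
For $\xi\in B$ and $1\leq j\leq n$, let
$$
\zeta_j(\xi):=\exp_{x_j}^{-1}\bigl(\alpha'(\omega_j)(\exp_{x_{j-1}}\xi_{j-1})\bigr)-A_j\xi_{j-1}.
$$
By~\eqref{eq:taylor}, $|\zeta_j(\xi)|\leq C_0(r^2+r^{1+\beta})\leq2C_0r^{1+\beta}$. By~\eqref{eq:norm} and~\eqref{eq:large}, the continuous map $\xi\mapsto Q\zeta(\xi)$ sends $B$ into itself. By Brouwer's theorem it has a fixed point $\xi$. For this point,~\eqref{eq:solve} reads $\xi_j=A_j\xi_{j-1}+\zeta_j(\xi)$, which means that the points $y_j:=\exp_{x_j}\xi_j$ satisfy
$$
y_j=\alpha'(\omega_j)y_{j-1}\quad\text{for }1\leq j\leq n.
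$$
Thus $y_n=\alpha'(w_n(\omega))y_0$, while $\dist(y_j,x_j)\leq r$ for all $j$. Taking $y=y_0$ in Definition~\ref{def:stable} proves the claim.
\end{proof}

\begin{remark}
The rate of convergence in Lemma~\ref{lem:stable} depends on $\alpha$, and we have no control over it. This is the reason for imposing relators at infinitely many lengths.
\end{remark}

\section{Random groups of positive density}\label{sec:random}

From now on, $G$ is a random group of positive density with parameters $\kappa$ and $(\ell_i)$. Randomness enters only through the following statement, an instance of the standard union bound known in learning theory as Occam's razor~\cite{BEHW}.

\begin{lemma}\label{lem:sample}
Let $\Y$ be a $\kappa$-small family of colorings that does not depend on the relators. Almost surely the following holds: for every sequence of colorings $\eta_i\in\Y_{\ell_i}$ such that $\eta_i$ vanishes on $R_i$, we have $|\eta_i|\to0$.
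\end{lemma}
\begin{proof}
Fix $0<\theta<1$. A given coloring $\eta$ of $W_{\ell_i}$ with $|\eta|\geq\theta$ vanishes on $R_i$ with probability at most $(1-\theta)^{\lceil e^{\kappa\ell_i}\rceil}\leq\exp(-\theta e^{\kappa\ell_i})$. So the probability that some $\eta\in\Y_{\ell_i}$ with $|\eta|\geq\theta$ vanishes on $R_i$ is at most
$$
P_\Y(\ell_i)\exp(-\theta e^{\kappa\ell_i}).
$$
For large $i$ this is at most $\exp(-\theta e^{\kappa\ell_i}/2)$, which is summable. By the Borel-Cantelli Lemma, almost surely only finitely many of these events occur. Now intersect over $\theta=1/2,1/3,\dots$.
\end{proof}

Note that although $\Y$ is fixed in advance, the colorings $\eta_i$ may depend on the relators. We treat shifts first, as that argument is the template for manifolds.

\begin{proof}[Proof of Theorem~\ref{thm:shift}]
Up to renaming the symbols, there are countably many triples $(\A,N,k)$. By Lemma~\ref{lem:shift-count}, almost surely the conclusion of Lemma~\ref{lem:sample} holds for all of the families $\Y(\A,N,k)$. Assume that it does.

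Let $X\subseteq\A^\Z$ be a subshift, let $\alpha\colon G\to\Aut(X)$ be a homomorphism, and let $x\in X$. Extend the maps $\alpha(s)$ to block codes $\varphi_s$ of a common range $N$. For each $k$, the colorings $\eta_{\varphi,x}$ in $\Y(\A,N,k)$ vanish on all of the relators. By Lemma~\ref{lem:sample} and~\eqref{eq:blank}, for large $i$ there is a blank word $u_k\in W_{\ell_i-2}$. Setting $z_k:=\alpha(u_k)x$, this says that $\alpha(v)z_k$ agrees with $x$ on $[-k,k]$ for all $v\in V(u_k)$.

Pass to a subsequence along which $V(u_k)=V_b$ is constant and $z_k$ converges to some $z\in X$. Then $\alpha(v)z=x$ for all $v\in V_b$. By Lemma~\ref{lem:letters}, $x$ is fixed by $G^+$, and $x$ was arbitrary.
\end{proof}

On a manifold we cannot choose the point $x$, since it is supplied by Lemma~\ref{lem:stable}. The same argument therefore yields only one fixed point.

\begin{lemma}\label{lem:fixed}
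Almost surely, for every $0<\beta\leq1$, every $C^{1+\beta}$ action of $G$ on a nonempty closed manifold has a point fixed by $G^+$.
\end{lemma}
\begin{proof}
By taking the product with a circle on which $G$ acts trivially, it suffices to consider manifolds of dimension $d\geq1$. Up to diffeomorphism there are countably many closed smooth manifolds. Choose a representative $M$ of each, give it a Riemannian metric, and set $\eps:=\kappa/(d+2)$, where $d=\dim M$. By~\eqref{eq:comp}, almost surely the conclusion of Lemma~\ref{lem:sample} holds for all of the countably many families $\Y(M,L,\eps)$. Assume that it does.

Let $\alpha\colon G\to\Diff^{1+\beta}(M)$ be an action and choose $L$ with $\alpha\in\Lip(M,L)$. Let $\mathcal C_i$ be the $\ell_i$-cell containing $\alpha$. Since $\alpha(w)=\id$ for all $w\in R_i$, the coloring $\eta_{\mathcal C_i}$ vanishes on $R_i$, and hence $|\eta_{\mathcal C_i}|\to0$. Set $n_i:=\ell_i-2$ and $r_i:=e^{-\eps n_i/2}$. By~\eqref{eq:blank} and Lemma~\ref{lem:stable}, for all large $i$ there is a word $u_i\in W_{n_i}$ that is both blank for $\eta_{\mathcal C_i}$ and $(\alpha,\eps)$-stable. Let $x_i$ be the point given by Definition~\ref{def:stable}, and set $z_i:=\alpha(u_i)x_i$.

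Fix $v\in V(u_i)$. Since $u_i$ is blank, there exists $\alpha'\in\mathcal C_i$ with $\alpha'(vu_i)=\id$. As $\Delta(\alpha,\alpha')\leq e^{-\eps\ell_i}\leq r_i^2$, stability gives a point $y$ such that $y$ and $y':=\alpha'(u_i)y$ satisfy
$$
\dist(y,x_i)\leq r_i,\qquad\dist(y',z_i)\leq r_i,\qquad\alpha'(v)y'=y.
$$
For all $s\in S$ and $p,p'\in M$, we have $\dist(\alpha(s)p,\alpha'(s)p')\leq L\,\dist(p,p')+r_i^2$. Applying this to the two letters of $v$,
\begin{align*}
\dist(\alpha(v)z_i,x_i)&\leq\dist(\alpha(v)z_i,\alpha'(v)y')+\dist(y,x_i)\\
&\leq L^2r_i+(L+1)r_i^2+r_i.
\end{align*}
This holds for every $v\in V(u_i)$, and the bound tends to $0$ as $i\to\infty$.

Pass to a subsequence along which $V(u_i)=V_b$ is constant, $z_i\to z$ and $x_i\to x$. Then $\alpha(v)z=x$ for all $v\in V_b$, and by Lemma~\ref{lem:letters} the point $x$ is fixed by $G^+$.
\end{proof}

To spread one fixed point over the whole manifold, we use a well known consequence of Thurston's stability theorem~\cite{Thurston}. We recall Thurston's argument to make clear that it applies at boundary points.

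\begin{lemma}\label{lem:open}
Let $H$ be a finitely generated group with no proper subgroup of finite index, acting by $C^1$ diffeomorphisms on a manifold $M$, possibly with boundary. Then the set of points fixed by $H$ is open.
\end{lemma}
\begin{proof}
By Mal'cev's theorem~\cite{Malcev}, finitely generated linear groups are residually finite. So every finite dimensional real representation of $H$ is trivial, as is every homomorphism from $H$ to $\R^d$, where $d=\dim M$. In particular, if $z$ is fixed by $H$, then $D_zg=\id$ for all $g\in H$.

Work in a chart that identifies a neighborhood of $z$ with $\R^d$ or with a half-space, and suppose that there are points $z_k\to z$ that are not fixed by $H$. For $g\in H$ and large $k$, set $c_k(g):=gz_k-z_k\in\R^d$. Let $\delta_k>0$ be the maximum of $|c_k|$ on a fixed finite symmetric generating set. For $g,h\in H$, the mean value inequality and the continuity of $Dg$ at $z$ give
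$$
c_k(gh)-c_k(g)-c_k(h)=(g-\id)(hz_k)-(g-\id)(z_k)=o(|c_k(h)|)
$$
as $k\to\infty$. By induction on word length, $c_k(g)/\delta_k$ is bounded for each $g$. Along a subsequence, $c_k/\delta_k$ therefore converges pointwise to a homomorphism $H\to\R^d$. This homomorphism sends some generator to a unit vector, a contradiction.
\end{proof}

The main theorem follows by combining the last two lemmas.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Assume that $G$ satisfies the conclusion of Lemma~\ref{lem:fixed}. If $H\leq G^+$ has finite index, then $G/H$ is a closed manifold of dimension zero on which $G$ acts. So $G^+$ fixes a coset, and since $G^+$ is normal in $G$, it follows that $H=G^+$. Moreover $G^+$ is finitely generated, as it has finite index in $G$. Thus Lemma~\ref{lem:open} applies to $G^+$.

Let $G$ act on a compact manifold $M$ by $C^{1+\beta}$ diffeomorphisms, and let $M'$ be the set of points that are not fixed by $G^+$. This set is open, it is closed by Lemma~\ref{lem:open}, and it is $G$-invariant because $G^+$ is normal. Hence $M'$ is a compact manifold on which $G$ acts. If $M'$ were nonempty, then either $M'$ or its boundary would be a nonempty closed manifold carrying a $C^{1+\beta}$ action of $G$ with no point fixed by $G^+$, contrary to Lemma~\ref{lem:fixed}. Therefore $G^+$ acts trivially on $M$.
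\end{proof}

\end{document}
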